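# Adjusting for more confounders than samples: the optimal exponent for every covariance spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study inference on one regression coefficient after adjustment for $p\sim\gamma n$ confounders, where $\gamma>1$, the covariance is unknown, and nothing is sparse. The covariance follows the generalized spiked model: its eigenvalue distribution tends to a law $H$, its bulk lies near a compact set $E$, and finitely many spikes have arbitrary size. We prove that the optimal detection boundary is $n^{-\omega/2+o(1)}$. Here $\omega$ is the probability that planar Brownian motion from $0$ leaves the region $\{u:\gamma\int t^2|u-t|^{-2}dH(t)>1\}$ before it hits $E$. One procedure attains this exponent for all $H$ at once and controls the type I error uniformly. The lower bound holds even when the eigenvalues are known. Its proof uses an entropy argument to show that the posterior law of a few population principal component scores is almost Gaussian.

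## 1. Introduction

We observe $n$ independent copies of $(W,A,Y)$, where $W\in\mathbb R^p$ has unknown covariance $\Sigma$ and

$$A=\theta^\top W+e_A,\qquad Y=\delta A+\beta^\top W+e_Y. \tag{1}$$

We want to test $\delta=0$, or to estimate $\delta$, when $p/n\to\gamma$.

In genetics one usually adjusts for a few principal components of $W$. Bhattacharya, Dey and Mukherjee [3] analysed this test in the generalized spiked model. They showed that its worst-case type I error tends to one when the spikes are bounded, and they left open how to repair it. The underlying question is: *given the spectrum of the confounders, how small an effect can any valid test detect?*

**Previous results.** The rate $n^{-1/2}$ is attained by least squares if $\gamma<1$, and by moment methods if $\Sigma$ is known [5, 6]. For $\gamma>1$ and unknown $\Sigma$, polynomial approximation gives consistent estimators of the residual variance [9] and of $\delta$ [6].

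The best previous result is due to Lu [11]. Suppose that the covariance of the regressors is only known to have spectrum in $[a,b]$. Lu proved that the minimax squared error is then of order $n^{-\alpha(b/a,\gamma)}$. The exponent $\alpha<1$ is the harmonic measure, seen from $0$, of the circle $|u-b|=\sqrt\gamma\,b$ in the disc slit along $[a,b]$.

That rate is a worst case over all spectra. It does not give the rate at a given spectrum. Also, $\alpha\to0$ as $b/a\to\infty$, so it gives no polynomial rate once there is a diverging spike.

**What is new.** We determine the exponent for every limiting spectrum and every compact bulk set, with spikes of any size. We attain it without knowing the limiting spectrum, with uniformly valid confidence intervals. Lu's exponent turns out to be the right one only when $H$ is the point mass at $b$. Every other $H$ allows a polynomially faster rate.

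The main difficulty is the lower bound. If $\Sigma$ has a general spectrum and random eigenvectors, the likelihood is a spherical integral of full rank. Proposition 11 avoids evaluating that integral.

Unlike Lu's worst-case theorem, our rates carry a factor $n^{o(1)}$.

## 2. Results

Fix $\gamma>1$ with $p/n\to\gamma$. Fix also $a>0$, a nonempty compact set $E\subset[a,\infty)$, an integer $k\ge0$, a constant $L\ge4$, and a sequence $r_n\to0$ in $[0,1]$. Put
$$E_n=\{t\ge a:\operatorname{dist}(t,E)\le r_n\}.$$
Let $\mathcal P_n$ be the set of laws (1) with the following properties.

* $\Sigma\succeq aI$, and all but at most $k$ eigenvalues of $\Sigma$ lie in $E_n$. The others, the *spikes*, have no upper bound.
* $W=\Sigma^{1/2}\xi$, where $\xi$ is centred and isotropic, and $\operatorname{Var}(\xi^\top B\xi)\le L\|B\|_F^2$ for all symmetric $B$. This covers independent coordinates with bounded fourth moments, and their rotations.
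* $W,e_A,e_Y$ are independent. The errors are centred, with variances at least $1/L$ and fourth moments at most $L$.
* $|\delta|,\|\theta\|,\|\beta\|\le L$.

Write $H_\Sigma$ for the empirical eigenvalue distribution of $\Sigma$, and $\delta_t$ for the point mass at $t$. For a probability measure $H$ on $E$, define

$$K=\Big\{u\in\mathbb C:\ \gamma\int\frac{t^2}{|u-t|^2}\,dH(t)>1\Big\}.$$

This is a bounded open set. It contains $0$ because $\gamma>1$. Set

$$\boxed{\ \omega(H)=\mathbb P\big(\text{planar Brownian motion from }0\text{ leaves }K\text{ before it hits }E\big)\in(0,1].\ }$$

**Theorem 1.**

**(a) Estimation.** There is an estimator $\hat\delta$, not depending on $H$, such that along every sequence of laws in $\mathcal P_n$ with $H_\Sigma\Rightarrow H$,
$$\mathbb E(\hat\delta-\delta)^2\le n^{-\omega(H)+o(1)}.$$
If $E$ is finite and $r_n=0$, the risk is $O(1/n)$ uniformly over $\mathcal P_n$.

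**(b) Valid inference.** There is a statistic $\hat\omega$ that tends to $\omega(H)$ in probability along every such sequence. For each $\varepsilon>0$,
$$\inf_{\mathcal P_n}\mathbb P\big(|\hat\delta-\delta|\le n^{-\hat\omega/2+\varepsilon}\big)\to1.$$

**(c) Lower bound.** For every $H$ on $E$ there are numbers $d_n=n^{-\omega(H)/2-o(1)}$ and diagonal $p\times p$ matrices $D_n\succeq aI$ with the following properties. First, $H_{D_n}\Rightarrow H$, and the largest distance from an eigenvalue of $D_n$ to $E$ tends to $0$. Second, let $\mathcal G_n(d)$ be the set of Gaussian laws (1) with $\delta=d$, unit error variances, $\|\theta\|,\|\beta\|\le1$, and $\Sigma$ orthogonally conjugate to $D_n$. Then

$$\inf_{|d|\le d_n}\ \inf_{\text{tests }\varphi}\Big\{\sup_{\mathcal G_n(0)}\mathbb E\varphi+\sup_{\mathcal G_n(d)}\mathbb E(1-\varphi)\Big\}\to1. \tag{2}$$

If $E$ is a finite union of nondegenerate intervals, the eigenvalues of $D_n$ can be taken in $E$.

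By (b), the test that rejects when $|\hat\delta|>n^{-\hat\omega/2+\varepsilon}$ has vanishing type I error over all of $\mathcal P_n$. Its power tends to one when $|\delta|\ge n^{-\omega(H)/2+2\varepsilon}$.

Suppose $r_n\to0$ slowly enough. Then (c) shows that no test improves this exponent. Moreover, the minimax squared error over the laws in $\mathcal P_n$ with $H_\Sigma$ within Lévy distance $r_n$ of $H$ is exactly $n^{-\omega(H)+o(1)}$.

The same exponent governs the residual variance $\operatorname{Var}(Y\mid W)$, which underlies heritability estimation. For the upper bound take $U=Y$ in Section 5. For the lower bound take $\Theta=\operatorname{diag}(0,1)$ in Section 4.4.

**Corollary 2.**

1. Let $K_0$ be the component of $K$ containing $0$. Then $\omega(H)=1$ if and only if $E\cap K_0$ has zero logarithmic capacity. In particular, $\omega(H)<1$ whenever $H$ has a density.
2. If $E=[a,b]$ with $a<b$, then $\omega(H)\ge\alpha(b/a,\gamma)$, with equality if and only if $H=\delta_b$.
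3. If $H=\delta_1$ and $E=[1,b]$ with $b\ge1+\sqrt\gamma$, then $\omega(H)=\frac4\pi\arctan\gamma^{-1/4}$.

Part 1 answers the repair question of [3] negatively whenever $H$ has a density. No test, whether or not it uses principal components, is both valid and of nontrivial worst-case power against $\delta=h/\sqrt n$. In the classical spiked model, where $E=\{1\}$, Theorem 1(a) gives the rate $n^{-1/2}$ for all spike strengths.

Part 3 describes white noise plus $o(p)$ factors of bounded strength. For $\gamma=2$ and $b=100$ it gives $\omega\approx0.89$, against the worst-case exponent $\alpha\approx0.15$.

*Proof.* (1) The equivalence is Kakutani's criterion for Brownian motion to hit a set. Let $t_0=\min\operatorname{supp}H$. If $|u-t_0|<\sqrt\gamma\,t_0$, then $|u-t|<\sqrt\gamma\,t$ for all $t\ge t_0$. So this disc lies in $K_0$. If $H$ has a density, the disc meets $E$ in a set of positive length, and hence of positive capacity.

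(2) For $H=\delta_b$, the set $K$ is Lu's disc. If $|u-b|\ge\sqrt\gamma\,b$ and $t<b$, then $|u-t|>\sqrt\gamma\,t$. So for any other $H$, the closure of $K$ lies inside that disc. With positive probability the path then leaves $K$, and afterwards first hits $E$, before reaching the circle.

(3) The domain is a disc slit along a radius. A square root maps it onto the upper half of the unit disc and sends $0$ to $i\gamma^{-1/4}$. The arc has harmonic measure $\frac4\pi\arctan y$ at $iy$. ∎

## 3. Preliminaries

For a finite positive measure $\tau$ with compact support in $(0,\infty)$, put

$$J_\tau(u)=\int\frac{t^2\,d\tau(t)}{|u-t|^2},\qquad K_\tau=\{J_\tau>1\},\qquad \psi_\tau(u)=u+\int\frac{tu}{u-t}\,d\tau(t).$$

Then $K=K_{\gamma H}$ and $\operatorname{Im}\psi_\tau(u)=(1-J_\tau(u))\operatorname{Im}u$. For measures on a fixed compact set, $J_\tau(u)$ is jointly lower semicontinuous in $(\tau,u)$. Indeed, it is the supremum over $\epsilon>0$ of the continuous functions $\int t^2(|u-t|^2+\epsilon)^{-1}d\tau$.

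**Fact 3** ([4, 14]). The map $\psi_\tau$ is a homeomorphism from $\{\operatorname{Im}u\ge0,\ J_\tau\le1\}$ onto the closed upper half-plane. It is conformal from $\{\operatorname{Im}u>0,\ J_\tau<1\}$ onto $\mathbb C^+$. Its inverse $u_\tau$ determines the generalized Marchenko–Pastur law $\mu_\tau$ through
$$m_\tau(z):=\int\frac{d\mu_\tau(x)}{x-z}=-\frac1{u_\tau(z)}.$$

**Lemma 4.** Let $J=J_{\gamma H}$ and $\overline K\subset\{|u|<R\}$. Almost surely, Brownian motion from $0$ does exactly one of the following.

(α) It hits $E$, and its path up to that time is a compact subset of $K$.

(β) It reaches a nonreal point with $J<1$ before it hits $E\cup\{|u|=R\}$.

The probability of (β) is $\omega(H)$. The function $\omega$ is weakly continuous on the probability measures on $E$.

*Proof.* The function $J$ decreases strictly in $|\operatorname{Im}u|$. Let $(s_-,s_+)$ be the component of $K\cap\mathbb R$ containing $0$. Then $K_0$ contains this interval and lies in the vertical strip over it. So $s_\pm$ are its only real boundary points, and the exit point is almost surely nonreal.

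Near a nonreal boundary point, $\{J=1\}$ is a smooth curve, and the path enters $\{J<1\}$ immediately. This proves the dichotomy and identifies the probability of (β).

Let $H_j\Rightarrow H$. A path of type (α) for $H$ has type (α) for $H_j$ when $j$ is large, by lower semicontinuity. A path of type (β) leaves $K_{\gamma H_j}$ before hitting $E$ when $j$ is large, because $J_{\gamma H_j}\to J$ off the real line. Bounded convergence gives $\omega(H_j)\to\omega(H)$. ∎

We also use the *two-constants inequality*. Let $f$ be holomorphic near a compact set on which $|f|\le M_1$. Stop Brownian motion from $0$ no later than its exit from that set. Suppose that $|f|\le M_0\le M_1$ at the stopping point with probability at least $q$. Then
$$|f(0)|\le M_0^{\,q}M_1^{\,1-q}.$$
This follows by optional stopping, since $\log|f|$ is subharmonic.

## 4. The lower bound

Fix $H$ and $\varepsilon\in(0,1)$, and write $\omega=\omega(H)$. Let $E'=\{t\ge a:\operatorname{dist}(t,E)\le\varepsilon\}$, which is a finite union of nondegenerate intervals. If $E$ is itself such a union, take $E'=E$ instead.

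**Proposition 5.** There are matrices $D_n$ with eigenvalues in $E'$ such that every weak limit point of $H_{D_n}$ is within total variation $2\varepsilon$ of $H$, and (2) holds with $d_n=n^{-\omega/2-2\varepsilon}$.

Theorem 1(c) follows by letting $\varepsilon\to0$ slowly with $n$. The rest of this section proves the proposition. Constants $c,C>0$ may depend on $\gamma,a,E,H,\varepsilon$.

### 4.1 A regular family of spectra

Put $\omega'=\min(1,\omega+\varepsilon)$. By Lemma 4 there is a compact set $\Omega_0\subset K$ containing $0$ such that the path hits $E$ before leaving $\Omega_0$ with probability at least $1-\omega'$. Let $\Omega=\Omega_0\cup E'$, and set

$$\tau_*=c_0\gamma\big((1-\zeta)H+\zeta\operatorname{Unif}(E')\big),\qquad 1-\zeta<c_0<1.$$

We have $J_{\tau_*}=\infty$ on $E'$. So we can fix $\zeta\le\varepsilon$ small enough that $\Omega\subset K_{\tau_*}$ for all such $c_0$.

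The function $J_{\tau_*}$ is strictly convex on each component of $\mathbb R\setminus E'$, so it has finitely many critical values there. Choose $c_0$ so that $1$ is not one of them.

Let $\mathcal T$ be the closed ball of radius $\rho$ about $\tau_*$, in the bounded-Lipschitz metric on positive measures on $E'$. It is compact and convex. For small $\rho$, every $\tau\in\mathcal T$ satisfies

$$\operatorname{dist}(\Omega,\mathbb C\setminus K_\tau)\ge c,\qquad |J_\tau'(s)|\ge c\ \text{ whenever } s\in\mathbb R,\ J_\tau(s)=1. \tag{3}$$

In particular, $u_\tau(z)$ stays at distance at least $c$ from $E'\cup\{0\}$, and $\tau(E')=J_\tau(0)>1$. All estimates below are uniform in $\tau\in\mathcal T$ and $t\in E'$.

**Lemma 6.**

(i) The support of $\mu_\tau$ consists of boundedly many intervals in $[c,C]$, whose lengths and gaps are at least $c$. On the support, the density is comparable to the square root of the distance to the nearest edge.

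(ii) Define, for $x$ in the support,
$$V_t^\tau(x)=\frac{|u_\tau(x)|^2}{|u_\tau(x)-t|^2}.$$
Then $V_t^\tau\,d\mu_\tau$ is the probability measure with Stieltjes transform $1/(t-u_\tau(z))$. The function $V_t^\tau$ extends to $\mathbb R$ so that $\log V_t^\tau$ has bounded $C^4$ norm and vanishes outside a fixed interval.

(iii) For $z\in\mathbb C^+$, we have $|u_\tau'(z)|\le C\big(1+\operatorname{dist}(z,\text{edges})^{-1/2}\big)$.

*Proof.* Drop $\tau$ from the notation. The functions $-1/u(z)$ and $1/(t-u(z))$ are bounded, map $\mathbb C^+$ into itself, and behave like $-1/z$ at infinity. So they are the Stieltjes transforms of probability densities, namely
$$\frac{\operatorname{Im}u(x)}{\pi|u(x)|^2}\qquad\text{and}\qquad\frac{\operatorname{Im}u(x)}{\pi|u(x)-t|^2}.$$
This proves the first claim of (ii).

Over a component of $K_\tau\cap\mathbb R$, write the upper boundary of $K_\tau$ as $u=s+i\sqrt{y(s)}$. Then
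$$\int\frac{t^2\,d\tau(t)}{(s-t)^2+y(s)}=1.$$
By (3) the denominators lie in $[c,C]$. The implicit function theorem shows that $y$ is smooth up to the endpoints, where it vanishes, with uniformly bounded derivatives of each order. The same bounds hold for
$$x(s)=\psi(u)=s+\int t\,d\tau+\int\frac{t^2(s-t)}{(s-t)^2+y(s)}\,d\tau.$$

Put $a_j=\int t^2(s-t)^j|u-t|^{-4}d\tau$, so that $a_0\asymp1$ and $a_2+ya_0=1$. Differentiation gives
$$y'=-\frac{2a_1}{a_0},\qquad x'=2ya_0+\frac{2a_1^2}{a_0}.$$
When $y=0$ we have $a_1=-J'(s)/2\ne0$. Compactness therefore gives $y+a_1^2\ge c$. Hence $x'\asymp1$ and $y+|y'|\ge c$. It follows that each component has length at least $c$, and that $y$ is comparable to the distance to its endpoints.

On a gap between components, $\psi'=1-J\ge0$. There $|J'|\ge c$ at both ends and $J''$ is bounded. So the image of the gap has length at least $c$. Finally, the imaginary part of $\psi(u)/u$ gives
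$$x=|u|^2\int\frac{t\,d\tau}{|u-t|^2}\ge c$$
on the support. This proves (i).

We have $V_t=(s^2+y)/((s-t)^2+y)$, and $s$ is a smooth function of $x$ with bounded derivatives. Extend $\log V_t$ past each edge by its Taylor polynomial times a cutoff. This completes (ii).

On $\{J\le1\}$ we have
$$\operatorname{Re}\psi'(u)=1-J(u)+2(\operatorname{Im}u)^2\int\frac{t^2\,d\tau}{|u-t|^4}.$$
So $\psi'$ vanishes there only at the real endpoints $s_e$, where $|\psi''|=|J'|\ge c$. Taylor's formula and compactness give $|\psi'(u)|\ge c\min(1,\min_e|u-s_e|)$. They also give $|\psi(u)-\psi(s_e)|\le C|u-s_e|^2$ near $s_e$. Since $u'=1/\psi'(u)$, (iii) follows. ∎

The function $V_t^\tau$ is a form of the eigenvector overlap of Ledoit and Péché [10].

### 4.2 Three estimates

Let $g_1,\dots,g_q$ be independent $N(0,I_n)$ vectors, and let
$$G=\frac1n\sum_{j\le q}t_jg_jg_j^\top,\qquad \tau=\frac1n\sum_{j\le q}\delta_{t_j}\in\mathcal T.$$
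Then $n<q\le Cn$. Let $\lambda_1<\dots<\lambda_n$ be the eigenvalues of $G$.

**Fact 7** (rigidity; Knowles and Yin [8, Definition 2.7 and Theorem 3.12]). Assume that $q\asymp n$ and $t_j\in[c,C]$, and that:

* the edges of $\mu_\tau$ are at least $c$ and are $c$-separated;
* $|m_\tau(x)+1/t_j|\ge c$ for every edge $x$ and every $j$;
* inside the support, at any fixed distance from the edges, the density is bounded below.

Let $x_i$ be the $(i-\frac12)/n$ quantile of $\mu_\tau$. Let $\hat\imath\ge1$ be its rank, counted from the nearer end of its support interval. Then for all fixed $\epsilon,D>0$ and large $n$, with probability at least $1-n^{-D}$,
$$|\lambda_i-x_i|\le n^{\epsilon-2/3}\,\hat\imath^{-1/3}\quad\text{for all }i.$$

The hypotheses hold by (3) and Lemma 6(i). By the square-root behaviour of the density, the $\mu_\tau$-mass between $\lambda_i$ and $x_i$ is then $O(n^{3\epsilon/2-1})$. Let $\Delta$ be the Kolmogorov distance between $\mu_\tau$ and the eigenvalue distribution of $G$. We obtain

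$$(\mathbb E\Delta^2)^{1/2}\le n^{-1+o(1)},\qquad \Big|\operatorname{tr}f(G)-n\int f\,d\mu_\tau\Big|\le n\Delta\int|f'|, \tag{4}$$

where the second bound is integration by parts.

Write $h$ for differential entropy and $\mathcal E(\mu)=\iint\log|x-y|\,d\mu(x)\,d\mu(y)$. The next lemma is a quantitative instance of Voiculescu's link between the two [16].

**Lemma 8.** We have
$$h(G)=c_n+\frac{n^2}2\mathcal E(\mu_\tau)+O(n^{1+o(1)}),$$
where $c_n$ depends only on $n$.

*Proof.* The law of $G$ is orthogonally invariant. Weyl's integration formula gives
$$h(G)=c_n+h(\lambda)+\tfrac12\,\mathbb E\sum_{i\ne j}\log|\lambda_i-\lambda_j|.$$
By the Jacobian of the singular value decomposition, the density of $\lambda$ is proportional to
$$\prod_{i<j}(\lambda_j-\lambda_i)\prod_i\lambda_i^{(q-n-1)/2}\int\exp\Big(-\frac n2\sum_i\lambda_i\,o_i^\top\operatorname{diag}(t_j)^{-1}o_i\Big)\,do,$$
where the integral is over orthonormal $n$-frames in $\mathbb R^q$.

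Let $f$ be the joint density of the spacings $\lambda_i-\lambda_{i-1}$, with $\lambda_0=0$. Increasing a spacing does not decrease either product. So, with $\Lambda=n^2/(2a)$,
$$f(v+w)\ge e^{-\Lambda\sum_i w_i}f(v)\qquad(v,w\in\mathbb R_+^n).$$
Integrating in $w$ gives $f\le\Lambda^n$. Hence $h(\lambda)\ge-Cn\log n$. Also $h(\lambda)\le Cn$, because $\mathbb E\operatorname{tr}G\le Cn$.

The same inequality shows that each single spacing has density at most $\Lambda$. So the smallest spacing $v_{\min}$ satisfies $\mathbb E\log_+^2(1/v_{\min})\le C\log^2n$.

Let $\ell(x)$ be $\log|x|$ clipped to $[-\log n,\log n]$. Apply (4) in each variable and use that $\mu_\tau$ has a bounded density. This gives
$$\sum_{i,j}\ell(\lambda_i-\lambda_j)=n^2\mathcal E(\mu_\tau)+O(n+n^2\Delta\log n).$$
Three corrections lead from this sum to $\sum_{i\ne j}\log|\lambda_i-\lambda_j|$.

* The diagonal terms contribute $O(n\log n)$.
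* Pairs at distance more than $n$ contribute at most $\sum_{i,j}(\lambda_i+\lambda_j)/n=2\operatorname{tr}G$.
* At most $n(C+2n\Delta)$ pairs are at distance less than $1/n$. Each contributes at most $\log_+(1/v_{\min})$.

Take expectations, using (4) and the Cauchy–Schwarz inequality. ∎

**Lemma 9.** Let $g=g_j$, $t=t_j$ and $V=V_t^\tau$. Then
$$\mathbb E\big[\log\det V(G)+g^\top(V(G)^{-1}-I)g\big]=n\int\log V\,d\mu_\tau+O(n^{o(1)}).$$

*Proof.* The determinant term is covered by (4). We show that the quadratic term has mean $O(n^{o(1)})$.

Take $z$ in a bounded subset of $\mathbb C^+$. Put $\eta=\operatorname{Im}z$, $m=m_\tau(z)$, and
$$X=n^{-1}g^\top(G-tgg^\top/n-z)^{-1}g.$$
The matrix in $X$ is independent of $g$. Interlacing and (4) give
$$|\mathbb EX-m|\le n^{-1+o(1)}\eta^{-1},\qquad \mathbb E|X-m|^2\le Cn^{-1}\eta^{-2}.$$
By the Sherman–Morrison formula,
$$\frac{g^\top(G-z)^{-1}g}n=\frac X{1+tX}=\frac m{1+tm}+\frac{X-m}{(1+tm)^2}-\frac{t(X-m)^2}{(1+tm)^2(1+tX)}.$$
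Here $|1+tm|\ge c$ by (3). Also $|1+tX|\ge\eta/|z|$, because $\operatorname{Im}(zX)\ge0$. Since $m/(1+tm)=1/(t-u_\tau)$,
$$\Big|\mathbb E\frac{g^\top(G-z)^{-1}g}n-\frac1{t-u_\tau(z)}\Big|\le n^{-1+o(1)}\eta^{-3}.$$

The function $f=1/V-1$ has compact support and bounded $C^4$ norm. It therefore has an almost analytic extension with $\bar\partial f=O(\eta^3)$. The Helffer–Sjöstrand formula and Lemma 6(ii) give
$$\mathbb E\,g^\top f(G)g=n\int fV\,d\mu_\tau+O(n^{o(1)}).$$
The integral equals $\int(1-V)\,d\mu_\tau=0$. ∎

**Lemma 10.** Let $\chi$ be a probability measure on $E'$, and let $v>0$. If $\tau$ and $\tau'=\tau+v\chi$ lie in $\mathcal T$, then
$$\mathcal E(\mu_{\tau'})-\mathcal E(\mu_\tau)=-v\iint\log V_t^{\tau'}(x)\,d\mu_{\tau'}(x)\,d\chi(t)+O(v^2).$$

*Proof.* For $0\le w\le v$, let $u_w,m_w,\mu_w$ correspond to $\tau+w\chi$. Differentiating $\psi(u_w(z))=z$ in $w$ gives
$$\partial_wu_w=-u_w'\int\frac{tu_w}{u_w-t}\,d\chi,\qquad \partial_wm_w=-\partial_z\int\log\Big(1-\frac t{u_w}\Big)d\chi.$$
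Integrate the second identity in $w$, and in $z$ from $i\infty$. Then take real parts and let $z$ tend to $x\in\mathbb R$. The result is
$$\int\log|x-y|\,d(\mu_v-\mu_0)(y)=\int_0^v\phi_w(x)\,dw,\qquad \phi_w(x):=\int\log\Big|1-\frac t{u_w(x)}\Big|\,d\chi(t).$$
Integrating against $\mu_v+\mu_0$ gives
$$\mathcal E(\mu_v)-\mathcal E(\mu_0)=\int_0^v\!\!\int\phi_w\,d(\mu_v+\mu_0)\,dw.$$

The first identity and Lemma 6(iii) show that
$$\int_{-C}^C|u_w-u_v|(x+i\eta)\,dx\le C'v,$$
uniformly in $\eta>0$, and hence also for $\eta=0$. By (3), both $\phi_w$ and the density of $\mu_w$ are bounded Lipschitz functions of $u_w$. So the energy difference is $2v\int\phi_v\,d\mu_v+O(v^2)$. On the support of $\mu_v$ we have $2\phi_v=-\int\log V_t^{\tau'}d\chi$. ∎

### 4.3 The posterior is almost Gaussian

Choose $q_0=\lfloor c_0\gamma n\rfloor$ weights in $E'$ whose measures $\tau_0=n^{-1}\sum_j\delta_{t_j}$ converge to $\tau_*$. Let $G_0$ be the corresponding matrix of Section 4.2.

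Let $s_1,\dots,s_M\in E'$ be arbitrary, with $1\le M=O(\log n)$. Put
$$\rho'=\tfrac12\min\big(\rho,(1-c_0)\gamma\big),\qquad N=\lfloor\rho'n/M\rfloor.$$
Add $N$ independent groups $\mathbf g_\ell=(g_{\ell1},\dots,g_{\ell M})$ of standard Gaussian vectors:
$$G_\ell=G_{\ell-1}+\frac1n\sum_{i\le M}s_i\,g_{\ell i}g_{\ell i}^\top,\qquad \tau_\ell=\tau_{\ell-1}+\frac1n\sum_{i\le M}\delta_{s_i}.$$
For large $n$, every $\tau_\ell$ lies in $\mathcal T$, and $q_0+NM\le p$.

**Proposition 11.** There is $\ell\in\{1,\dots,N\}$ such that
$$\Gamma_\ell:=\mathbb E\,\mathrm{KL}\Big(\operatorname{Law}(\mathbf g_\ell\mid G_\ell)\ \Big\|\ \bigotimes_{i\le M}N\big(0,V_{s_i}^{\tau_\ell}(G_\ell)\big)\Big)\le n^{o(1)}.$$

*Proof.* Compare both laws with the standard Gaussian prior of $\mathbf g_\ell$. Writing $V_i=V_{s_i}^{\tau_\ell}(G_\ell)$, we get
$$\Gamma_\ell=I(\mathbf g_\ell;G_\ell)+\frac12\sum_{i\le M}\mathbb E\big[\log\det V_i+g_{\ell i}^\top(V_i^{-1}-I)g_{\ell i}\big].$$
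Given $\mathbf g_\ell$, the matrix $G_\ell$ is a translate of $G_{\ell-1}$. So the mutual information is $h(G_\ell)-h(G_{\ell-1})$.

Apply Lemma 9, and then Lemma 10 with $v=M/n$:
$$\Gamma_\ell=h(G_\ell)-h(G_{\ell-1})-\frac{n^2}2\big[\mathcal E(\mu_{\tau_\ell})-\mathcal E(\mu_{\tau_{\ell-1}})\big]+O(Mn^{o(1)}+M^2).$$
Sum over $\ell$. Both differences telescope, and by Lemma 8 they cancel up to $n^{1+o(1)}$. Hence $\sum_\ell\Gamma_\ell\le n^{1+o(1)}$. There are $N\ge cn/\log n$ terms, so one of them is at most $n^{o(1)}$. ∎

The error in Lemma 8 is as large as a single entropy increment, but telescoping means that it is paid only twice. This step is in the spirit of the area theorems of coding theory [12].

### 4.4 Two indistinguishable priors

We obtain the priors by duality, a standard device in functional estimation; see for example [13]. Put $d_*=n^{-\omega'/2}$.

**Lemma 12.** There are $O(\log n)$ nodes $t_i\in E'$ and real weights $\nu_i$ with $\sum|\nu_i|\le1$ such that, for every $\tau\in\mathcal T$,
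$$\Big|d_*+\sum_i\nu_iV_{t_i}^\tau(x)\Big|\le Cn^{-1/2}\qquad(x\in\operatorname{supp}\mu_\tau).$$

*Proof.* Let $f$ be holomorphic near $\Omega$. By the choice of $\Omega_0$, the two-constants inequality gives $|f(0)|\le\|f\|_{E'}^{1-\omega'}\|f\|_\Omega^{\omega'}$, in supremum norms. Therefore
$$d_*|f(0)|\le\max\big(\|f\|_{E'},\ n^{-1/2}\|f\|_\Omega\big).$$
By the Hahn–Banach and Riesz theorems, there are complex measures $\nu$ on $E'$ and $\nu'$ on $\Omega$, with $\|\nu\|\le1$ and $\|\nu'\|\le n^{-1/2}$, such that for all these $f$,
$$d_*f(0)+\int f\,d\nu=\int f\,d\nu'.$$

Take $f(t)=|u|^2/\big((u-t)(\bar u-t)\big)$ with $u=u_\tau(x)$. By (3), this function is holomorphic and uniformly bounded on a fixed neighbourhood of $\Omega$. Also $f(0)=1$, and $f(t)=V_t^\tau(x)$ on $E'$. Replacing $\nu$ by its real part gives
$$\Big|d_*+\int V_t^\tau(x)\,d\nu(t)\Big|\le Cn^{-1/2}.$$

By Bernstein's approximation theorem, on each interval of $E'$ these functions are within $1/n$ of polynomials of degree $C\log n$. Apply Carathéodory's theorem to the positive and negative parts of $\nu$ on each interval. This replaces $\nu$ by a measure with $O(\log n)$ atoms, no larger total variation, and the same moments up to that degree on each interval. ∎

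*Proof of Proposition 5.* Let $s_1,\dots,s_M$ list each node of Lemma 12 twice. Choose $\ell$ by Proposition 11, and write $G=G_\ell$ and $V_i=V_{t_i}^{\tau_\ell}$.

Let $D_n$ contain all $q_0+NM$ weights of Section 4.3, padded to size $p$ with points of $E$. Every limit point of $H_{D_n}$ dominates $\tau_*/\gamma\ge(1-\zeta)^2H$. So it is within total variation $2\varepsilon$ of $H$.

*The priors.* Let $Z$ be the $n\times p$ standard Gaussian matrix whose columns are the vectors attached to these weights. Let $O$ be an independent Haar orthogonal matrix, and set $\mathbf W=ZD_n^{1/2}O^\top$. Given $O$, the rows of $\mathbf W$ are independent $N(0,OD_nO^\top)$ vectors.

Let $|d|\le n^{-\omega/2-2\varepsilon}$, and write $d=\epsilon d_*$. Then $|\epsilon|\le n^{-\varepsilon}$. For $j\in\{0,1\}$ define
$$\Theta=\begin{pmatrix}0&1\\1&d\end{pmatrix},\qquad N_j=I_2+jd\,\Theta,\qquad B_{ji}=2|\epsilon\nu_i|I_2+j\epsilon\nu_i\Theta.$$
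The matrices $B_{ji}$ are positive semidefinite, and $\sum_i\|B_{ji}\|\le4|\epsilon|$. Also $N_j\succeq I_2/2$ for large $n$.

Let $Z_i$ be the $n\times2$ matrix formed by the two vectors of group $\ell$ with weight $t_i$. Let $\Xi$ be an independent $n\times2$ standard Gaussian matrix. Under hypothesis $j$, set
$$[\mathbf A\ \ \mathbf Y]=\sum_iZ_iB_{ji}^{1/2}+\Xi N_j^{1/2}. \tag{5}$$
Given $O$, the first term is linear in $\mathbf W$, with coefficients of norm $O(|\epsilon|^{1/2})$. The matrix $N_j$ is the covariance of $(e_A,\,jd\,e_A+e_Y)$ for independent standard errors. So the law of the data is a mixture over $\mathcal G_n(jd)$.

*Reduction.* The matrix $\mathbf W\mathbf W^\top/n$ is $G$ plus a matrix independent of $(G,\mathbf A,\mathbf Y)$. Given $Z$ and $\Xi$, the matrix $\mathbf W$ is uniform among matrices with that Gram matrix. Thus, under both hypotheses, the data arise from $(G,\mathbf A,\mathbf Y)$ through the same Markov kernel. It suffices to show that the laws $P_0,P_1$ of this triple merge in total variation.

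*Gaussian surrogates.* Define $Q_j$ like $P_j$, but given $G$ draw the $Z_i$ from the Gaussian law of Proposition 11.

The covariances $V_i(G)$ are bounded. Talagrand's inequality [15] states that
$$W_2^2\big(P,N(0,V)\big)\le2\|V\|\,\mathrm{KL}\big(P\,\|\,N(0,V)\big).$$
So the two conditional laws of $(Z_i)$ can be coupled with mean squared distance at most $C\Gamma_\ell$.

The linear map in (5) has squared norm at most $4|\epsilon|$, and independent Gaussian noise is then added. Joint convexity of KL divergence gives
$$\mathrm{KL}(P_j\|Q_j)\le C|\epsilon|\,\Gamma_\ell\le n^{-\varepsilon+o(1)}.$$

*Comparison of the surrogates.* Under $Q_j$, given $G$, the pair $(\mathbf A,\mathbf Y)$ is centred Gaussian with covariance
$$N_j\otimes I_n+\sum_iB_{ji}\otimes V_i(G).$$
Both covariances have spectrum in $[c,C]$. They differ by $\epsilon\,\Theta\otimes F(G)$, where $F=d_*+\sum_i\nu_iV_i$. The function $F^2$ has total variation $O(1)$. So (4) and Lemma 12 give
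$$\mathrm{KL}(Q_1\|Q_0)\le C\epsilon^2\,\mathbb E\operatorname{tr}F(G)^2\le C\epsilon^2\Big(n\int F^2d\mu_{\tau_\ell}+n^{o(1)}\Big)\le n^{-2\varepsilon+o(1)}.$$

Pinsker's inequality and the triangle inequality give $\mathrm{TV}(P_0,P_1)\to0$, uniformly in $d$. This proves (2). ∎

## 5. The upper bound

Like Lu [11], we use ridge statistics with complex penalties and analytic continuation. Lu integrates them against a fixed filter on a fixed circle. We instead use a minimum-distance fit, in the manner of El Karoui [7]. The fit adapts to $H$ and absorbs the spikes.

### 5.1 The estimator

Each response $U\in\{A,\ A+Y,\ A-Y\}$ has the form $U=b^\top W+e$, where $e$ is independent of $W$ and has bounded fourth moment. The variance $\sigma_U^2$ of $e$ satisfies $\sigma_U^2\ge1/L$ and $\sigma_U^2+\|b\|^2\le5L^4$. Moreover,
$$\delta=\frac{\sigma^2_{A+Y}-\sigma^2_{A-Y}}{4\sigma_A^2}.$$
We define $\hat\delta$ by inserting estimates of the three variances, truncating the denominator below at $4/L$, and clipping the result to $[-L,L]$. It is enough to estimate $\sigma^2=\sigma_U^2$ on an event of probability $1-O(1/n)$.

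Let $(t_j,o_j)$ be the eigenpairs of $\Sigma$, and put
$$\varrho=\sigma^2\delta_0+\sum_jt_j\langle b,o_j\rangle^2\delta_{t_j},\qquad S_\varrho(u)=\int\frac{d\varrho(t)}{t-u}.$$
Let $\mathcal M_n$ be the class of positive measures $\varrho'$ with $\int(1+t)^{-1}d\varrho'\le5L^4$ that are supported on $\{0\}\cup E_n$ and at most $k$ further points of $[a,\infty)$. Then $\varrho\in\mathcal M_n$.

From the data, form
$$G=\frac{\mathbf W\mathbf W^\top}n,\qquad \hat u(z)=-\frac n{\operatorname{tr}(G-z)^{-1}},\qquad Q(z)=\frac{\mathbf U^\top(G-z)^{-1}\mathbf U}n.$$
Use the norm
$$\|f\|_*^2=\int_{\mathbb C^+}|f(z)|^2e^{-|z|-1/\operatorname{Im}z}\,d^2z.$$
Let $\hat\varrho$ minimise $\|Q-S_{\varrho'}\circ\hat u\|_*$ over $\varrho'\in\mathcal M_n$, to within $1/n$. It can be chosen measurably from a countable dense family. Set $\hat\sigma^2=\hat\varrho(\{0\})$.

### 5.2 A resolvent estimate that is uniform in the spikes

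Put $\eta=\operatorname{Im}z$. In this subsection, $\lesssim$ hides a factor $C(1+|z|+1/\eta)^C$, uniformly over $\mathcal P_n$. All such factors are integrable against the weight in $\|\cdot\|_*$.

**Lemma 13.** There are an event $\mathcal A$ of probability $1-O(1/n)$ and a deterministic holomorphic function $\bar u$ on $\mathbb C^+$, with $\operatorname{Im}\bar u\ge\eta$ and $|\bar u|\lesssim1$, such that
$$\mathbb E\,\mathbf 1_{\mathcal A}\big(|\hat u-\bar u|^2+|Q-S_\varrho(\bar u)|^2\big)\lesssim1/n.$$
If $H_\Sigma\Rightarrow H$, then $\bar u\to u_{\gamma H}$ locally uniformly.

*Proof.* Let $Z$ have rows $\xi_i^\top$. Obtain $\Sigma_0$ from $\Sigma$ by replacing each spike by $a$. Put
$$G_0=Z\Sigma_0Z^\top/n,\qquad \bar m=\mathbb E\,n^{-1}\operatorname{tr}(G_0-z)^{-1},\qquad \bar u=-1/\bar m.$$
Here bars mark deterministic quantities, not complex conjugates.

Let $\mathcal A=\{\operatorname{tr}G_0\le Cn,\ \|\mathbf e\|^2\le Cn\}$. By Chebyshev's inequality it has probability $1-O(1/n)$.

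The Stieltjes transform $m$ of any probability measure satisfies $\operatorname{Im}m\ge\eta|m|^2$. Hence $\operatorname{Im}\bar u\ge\eta$ and $\operatorname{Im}\hat u\ge\eta$. Jensen's inequality gives $\operatorname{Im}\bar m\ge\eta/(|z|+C)^2$, so $|\bar u|\lesssim1$. On $\mathcal A$, interlacing shows that $n-k$ eigenvalues of $G$ have sum at most $Cn$. So $|\hat u|\lesssim1$ there too.

*Step 1: no spikes.* This step is the standard leave-one-out argument [1, 2]. Put
$$w_i=\Sigma_0^{1/2}\xi_i,\qquad S=\frac1n\sum_iw_iw_i^\top,\qquad R=(S-z)^{-1}.$$
Let $R_1$ be the resolvent with $w=w_1$ omitted, and let
$$\kappa=\frac1{1+w^\top R_1w/n}=-z\,[(G_0-z)^{-1}]_{11}.$$
Then $|\kappa|\le|z|/\eta$, $\ \mathbb E\kappa=-z\bar m$, and $R-R_1=-\kappa R_1ww^\top R_1/n$.

For unit vectors $v,v'$ this gives $\mathbb E|v^\top(R-R_1)v'|^2\lesssim n^{-2}$. We also have the usual rank-one bound $|\operatorname{tr}B(R-R_1)|\le\|B\|/\eta$. By the Efron–Stein inequality, the variables
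$$v^\top Rv',\qquad n^{-1}\operatorname{tr}R,\qquad n^{-1}\operatorname{tr}\Sigma_0R_1$$
all have variance $\lesssim1/n$. The assumption on quadratic forms then gives $\operatorname{Var}(1/\kappa)\lesssim1/n$. Since $|\kappa|\lesssim1$, also $\operatorname{Var}\kappa\lesssim1/n$.

The matrix $G-G_0$ has rank at most $k$. So the variance bound for $n^{-1}\operatorname{tr}R$ proves the claim about $\hat u-\bar u$.

Next, with errors $\lesssim n^{-1/2}$ in operator norm,
$$I+z\,\mathbb ER=\mathbb E\,SR=\mathbb E\,\kappa ww^\top R_1\approx-z\bar m\,\Sigma_0\,\mathbb ER.$$
Since $\|(I+\bar m\Sigma_0)^{-1}\|\le|\bar u|/\eta$, solving for $\mathbb ER$ gives
$$\|\mathbb E\,SR-\Sigma_0(\Sigma_0-\bar u)^{-1}\|\lesssim n^{-1/2}. \tag{6}$$

Take traces in (6), and use $n^{-1}\mathbb E\operatorname{tr}SR=1+z\bar m$. If $H_\Sigma\Rightarrow H$, every limit point $u$ of $\bar u(z)$ then satisfies $\psi_{\gamma H}(u)=z$ and $\operatorname{Im}u>0$. By Fact 3, $u=u_{\gamma H}(z)$. Vitali's theorem gives locally uniform convergence.

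Now put $\tilde Z=[Z,\ \mathbf e/\sigma]$ and $D_0=\Sigma_0\oplus0$. For unit vectors $v,v'\in\mathbb R^{p+1}$, we claim that
$$\mathbb E\big|n^{-1}v^\top\tilde Z^\top(G_0-z)^{-1}\tilde Zv'-v^\top(D_0-\bar u)^{-1}v'\big|^2\lesssim1/n. \tag{7}$$
The upper left block of the random matrix is $\Sigma_0^{-1/2}SR\,\Sigma_0^{-1/2}$. It is covered by (6) and the variance bound.

For the other blocks, condition on $Z$. The mixed terms have mean zero and variance $\lesssim1/n$, because $\|(G_0-z)^{-1}Z\|\lesssim\sqrt n$. The corner entry has mean $n^{-1}\operatorname{tr}(G_0-z)^{-1}$ and variance $\lesssim1/n$. This proves (7).

*Step 2: restoring the spikes.* Put $y=(\Sigma^{1/2}b,\sigma)$ and $D=\Sigma\oplus0$. Then
$$\mathbf U=\tilde Zy,\qquad S_\varrho(u)=y^\top(D-u)^{-1}y.$$
Let the orthonormal columns of $\Phi$ be the spike eigenvectors and one more vector, chosen so that $y=\Phi y_0$ for some $y_0$. Then $D=D_0+\Phi\Lambda\Phi^\top$ with $\Lambda\succeq0$ diagonal. Whatever the size of the spikes,
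$$\|(I+\Lambda)^{-1}y_0\|\le C.$$
Define the following complex symmetric matrices, of size at most $k+1$:
$$P=n^{-1}\Phi^\top\tilde Z^\top(G_0-z)^{-1}\tilde Z\Phi,\qquad \bar P=\Phi^\top(D_0-\bar u)^{-1}\Phi.$$
When $P$ is invertible, Woodbury's identity gives
$$Q=y_0^\top(P^{-1}+\Lambda)^{-1}y_0,\qquad S_\varrho(\bar u)=y_0^\top(\bar P^{-1}+\Lambda)^{-1}y_0.$$

We have $\operatorname{Im}\bar P\succeq\eta(C+|\bar u|)^{-2}I$, so $\|\bar P^{-1}\|\lesssim1$. Also $(\bar P^{-1}+\Lambda)^{-1}=\Phi^\top(D-\bar u)^{-1}\Phi$ has norm at most $1/\eta$. Therefore
$$\|(\bar P^{-1}+\Lambda)^{-1}(I+\Lambda)\|=\|I+(\bar P^{-1}+\Lambda)^{-1}(I-\bar P^{-1})\|\lesssim1.$$

Suppose $\|P-\bar P\|$ is below a suitable inverse polynomial in $1+|z|+1/\eta$. Then Neumann series give the same bounds for $P$, and the resolvent identity yields
$$|Q-S_\varrho(\bar u)|\lesssim\|P-\bar P\|.$$
Otherwise this inequality still holds on $\mathcal A$, because there $|Q|+|S_\varrho(\bar u)|\lesssim1$. For $Q$, this bound follows from $\mathbf U=\mathbf Wb+\mathbf e$ and the singular value decomposition of $\mathbf W$. Now apply (7). ∎

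### 5.3 Proof of Theorem 1(a)

Let $H_\Sigma\Rightarrow H$, and put $J=J_{\gamma H}$ and $T=S_{\hat\varrho}-S_\varrho$.

For every $\varrho'\in\mathcal M_n$ we have $|S_{\varrho'}(\hat u)-S_{\varrho'}(\bar u)|\lesssim|\hat u-\bar u|$. Lemma 13 and the minimising property of $\hat\varrho$ therefore give
$$\mathbb E\,\mathbf 1_{\mathcal A}\|T\circ\bar u\|_*^2\le C/n.$$

Let $\Gamma$ be a compact set of nonreal points on which $J<1$. By Fact 3 and Rouché's theorem, there is a compact subset of $\mathbb C^+$ whose image under $\bar u$, for large $n$, contains each point of $\Gamma$ or its conjugate. The function $|T|$ is invariant under conjugation, and $T\circ\bar u$ is holomorphic. So the mean value inequality gives
$$\mathbb E\,\mathbf 1_{\mathcal A}\sup_\Gamma|T|^2\le C_\Gamma/n. \tag{8}$$

Let $s_j\ge a$ be the atoms of $\varrho$ and $\hat\varrho$ outside $\{0\}\cup E_n$. There are at most $2k$ of them. Set
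$$F(u)=-u\,T(u)\prod_j(1-u/s_j).$$
This function is holomorphic off $E_n$, and $F(0)=\hat\sigma^2-\sigma^2$.

Fix $0<r<a$, and take $R$ as in Lemma 4. The mass at $s_j$ is at most $Cs_j$, and $(1-u/s_j)/(s_j-u)=1/s_j$. Hence, for large $n$,
$$|F|\le C_r\quad\text{on }\{|u|\le R,\ \operatorname{dist}(u,E)\ge r\},$$
uniformly in the spikes.

Let $\Gamma_r=\{|u|\le R,\ |\operatorname{Im}u|\ge r,\ J(u)\le1-r\}$. Stop Brownian motion when it first reaches $\Gamma_r$, the circle $|u|=R$, or distance $r$ from $E$. Let $q_r$ be the probability that it stops in $\Gamma_r$. A path of type (β) in Lemma 4 does so for all small $r$. Therefore $\liminf_{r\to0}q_r\ge\omega(H)$.

The two-constants inequality gives $|F(0)|\le C_r(\sup_{\Gamma_r}|T|)^{q_r}$. By (8) and Jensen's inequality,
$$\mathbb E\,\mathbf 1_{\mathcal A}(\hat\sigma^2-\sigma^2)^2\le C_r\,n^{-q_r}.$$
Since $r$ is arbitrary, this proves the first claim of (a).

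Now let $E$ be finite and $r_n=0$. Then $F(u)\prod_{t\in E}(1-u/t)$ is a polynomial of degree at most $2k+|E|$. Its value at $0$ is bounded by a constant times its supremum on any fixed disc. So (8) gives risk $O(1/n)$. Every sequence of laws in $\mathcal P_n$ has a subsequence along which $H_\Sigma$ converges, so this bound is uniform. ∎

### 5.4 Proof of Theorem 1(b)

Let $\hat H$ be a probability measure on $E$ that minimises, to within $1/n$, the Lévy distance between $\mu_{\gamma\hat H}$ and the eigenvalue distribution of $G$. Put $\hat\omega=\omega(\hat H)$.

If $H_\Sigma\Rightarrow H$, Lemma 13 shows that the eigenvalue distribution of $G$ tends to $\mu_{\gamma H}$ in probability. The map $H\mapsto\mu_{\gamma H}$ is continuous on a compact space. It is injective, because $\mu_\tau$ determines $\psi_\tau$ and hence $\tau$. So $\hat H\Rightarrow H$ in probability. Lemma 4 then gives $\hat\omega\to\omega(H)$ in probability.

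Suppose the coverage claim failed. It would then fail along a subsequence of laws with $H_\Sigma\Rightarrow H$, for some $H$ on $E$. Along that subsequence $\hat\omega\to\omega(H)$, and part (a) with Markov's inequality gives a contradiction. ∎

## 6. What is not proved

We determine the exponent, not the factor $n^{o(1)}$. The interval in Theorem 1(b) is conservative, since its coverage tends to one. The procedure does not use $H$, but it does use the set $E_n$ and the bounds $a,k,L$.

## References

1. Z. D. Bai, B. Q. Miao and G. M. Pan. On asymptotics of eigenvectors of large sample covariance matrix. *Ann. Probab.* 35 (2007).
2. Z. D. Bai and W. Zhou. Large sample covariance matrices without independence structures in columns. *Statist. Sinica* 18 (2008).
3. S. Bhattacharya, R. Dey and R. Mukherjee. PC adjusted testing for low-dimensional parameters. arXiv:2209.10774.
4. P. Biane. On the free convolution with a semi-circular distribution. *Indiana Univ. Math. J.* 46 (1997).
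5. J. Bradic, J. Fan and Y. Zhu. Testability of high-dimensional linear models with nonsparse structures. *Ann. Statist.* 50 (2022).
6. X. Chen, L. Liu and R. Mukherjee. Method-of-moments inference for GLMs and doubly robust functionals under proportional asymptotics. arXiv:2408.06103.
7. N. El Karoui. Spectrum estimation for large dimensional covariance matrices using random matrix theory. *Ann. Statist.* 36 (2008).
8. A. Knowles and J. Yin. Anisotropic local laws for random matrices. *Probab. Theory Related Fields* 169 (2017).
9. W. Kong and G. Valiant. Estimating learnability in the sublinear data regime. arXiv:1805.01626.
10. O. Ledoit and S. Péché. Eigenvectors of some large sample covariance matrix ensembles. *Probab. Theory Related Fields* 151 (2011).
11. J. Lu. Optimal linear functional estimation for proportionally high-dimensional linear models. arXiv:2610.06875 (2026).
12. C. Méasson, A. Montanari and R. Urbanke. Maxwell construction: the hidden bridge between iterative and maximum a posteriori decoding. *IEEE Trans. Inform. Theory* 54 (2008).
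13. Y. Polyanskiy and Y. Wu. Dualizing Le Cam's method for functional estimation. arXiv:1902.05616.
14. J. W. Silverstein and S.-I. Choi. Analysis of the limiting spectral distribution of large dimensional random matrices. *J. Multivariate Anal.* 54 (1995).
15. M. Talagrand. Transportation cost for Gaussian and other product measures. *Geom. Funct. Anal.* 6 (1996).
16. D. Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory, I. *Comm. Math. Phys.* 155 (1993).
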